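\documentclass[12pt,a4paper,reqno]{amsart}

\usepackage[margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\va}{\mathbf{a}}
\newcommand{\vb}{\mathbf{b}}
\newcommand{\ve}{\mathbf{e}}
\newcommand{\vf}{\mathbf{f}}
\newcommand{\vg}{\mathbf{g}}
\newcommand{\vh}{\mathbf{h}}
\newcommand{\vn}{\mathbf{n}}
\newcommand{\vr}{\mathbf{r}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\htop}{h_{\mathrm{top}}}

\title[Furstenberg's theorem for linear recurrences]{Furstenberg's density theorem for linear recurrences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{11J71, 11B37, 11J86, 37A44}
\keywords{Density modulo one, linear recurrences, measure rigidity, linear forms in logarithms}

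\begin{document}

\begin{abstract}
We extend Furstenberg's theorem on the density of $\{2^m3^n\alpha\}$ to linear recurrences. For unbounded integer linear recurrences $(u_m)$ and $(v_n)$ we prove that
\[\{u_mv_n\alpha : m,n\ge 0\}\quad\text{is dense modulo one for all}\quad\alpha\in\R\setminus\Q\]
if and only if one of the recurrences has a repeated root or their roots generate a group of rank at least two. We also prove that $P(m,n)a^mb^n$ is dense modulo one whenever $a$ and $b$ are multiplicatively independent and the polynomial $P$ has an irrational coefficient. The main tools are linear forms in logarithms and a measure rigidity theorem of Einsiedler and Lindenstrauss.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Write $\N_0=\N\cup\{0\}$, and call a function $\N_0^2\to\R$ \emph{dense} if its values are dense modulo one. Furstenberg's theorem \cite{Fur} states that if $a,b\in\N$ are multiplicatively independent then
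\begin{equation}\label{eqn:fur}
(m,n)\mapsto a^mb^n\alpha\quad\text{is dense for every}\quad\alpha\in\R\setminus\Q .
\end{equation}
The sequences $a^m$ and $b^n$ are linear recurrences of order one, and much work has gone into replacing $a^mb^n$ by more general recurrences in two variables.

Berend extended Furstenberg's theorem to irreducible actions on tori \cite{Ber1} and to real algebraic $a$ and $b$ \cite{Ber2}, and Wang \cite{Wan} treated irreducible actions by toral automorphisms which are not hyperbolic. Kra \cite{Kra} proved density for sums of several terms of the form (\ref{eqn:fur}), and she also allowed an added term which depends on only one of the two exponents. Sums with algebraic bases were studied by Urban (see \cite{Urb}) and by Gorodnik and Kadyrov \cite{GK}, and real polynomials evaluated at $a^mb^n$ by Frantzikinakis, Host, and Kra \cite{FHK}.

Repeated roots lead to polynomial coefficients, and here less is known. Abramoff and Berend \cite{AB} established the density of
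\begin{equation}\label{eqn:AB}
\binom{m+n}{d}a^mb^n\alpha\qquad\text{and}\qquad P(m)a^mb^n,
\end{equation}
where $\alpha$ is irrational and $P$ has an irrational coefficient. To our knowledge the case of a general polynomial $P(m,n)$ has remained open, as has that of a product of two general linear recurrences. We settle both problems. The associated actions on tori may be reducible, may have Jordan blocks and isometric directions, and may have factors of rank one in several directions, so one cannot hope to describe their orbit closures.

By an \emph{exponential polynomial} we mean a finite sum
\begin{equation}\label{eqn:exppoly}
F(\vn)=\sum_\lambda P_\lambda(\vn)\lambda^{\vn},\qquad \vn=(m,n),\quad \lambda^{\vn}=\lambda_1^m\lambda_2^n,
\end{equation}
where $\lambda=(\lambda_1,\lambda_2)$ runs over pairs of non-zero algebraic integers and $P_\lambda\in\C[m,n]$. The pairs with $P_\lambda\ne0$ are the \emph{roots} of $F$. A pair $\lambda$ is \emph{independent} if $\lambda^{\vn}\neq1$ for all non-zero $\vn\in\Z^2$, and it is \emph{expanding} if $\max(|\lambda_1|,|\lambda_2|)>1$. Finally a function is \emph{split} if it is a finite sum of functions of the form $f(am+bn)$, with $a,b\in\Z$ and with $f:\Z\to\R$ arbitrary. Our first result says that one suitable independent root forces density, whatever the other terms may be.

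\begin{theorem}\label{thm:1}
Let $F$ be a real valued exponential polynomial, let $\lambda$ be an independent pair, and put $K=\Q(\lambda_1,\lambda_2)$. Let $m^in^j$ be a monomial with $i+j\ge\deg P_{\sigma\lambda}$ for all embeddings $\sigma:K\to\C$, and let $c_\sigma$ be its coefficient in $P_{\sigma\lambda}$. Suppose that there is no $\beta\in K$ for which
\begin{equation}\label{eqn:hyp1}
c_\sigma=\sigma\beta\quad\text{whenever $\sigma\lambda$ is expanding.}
\end{equation}
Then $F+w$ is dense for every split function $w$.
\end{theorem}

The proof obtains positive entropy from a difference set, in which many well separated points are found by means of linear forms in logarithms. Difference sets already appear in \cite{Fur}, and this way of turning them into entropy was used on the circle by Bourgain, Lindenstrauss, Michel, and Venkatesh \cite{BLMV} and by Harrap and Haynes \cite[Section 3]{HH}. Measure rigidity then supplies a measure which is invariant under a subtorus, and we show that this is enough to remove all remaining terms by differencing. For integer bases the theorem takes the following form, which contains both cases of (\ref{eqn:AB}).

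\begin{corollary}\label{cor:1}
Let $(a_1,b_1),\dots,(a_s,b_s)$ be distinct pairs of positive integers and let $P_1,\dots,P_s\in\R[m,n]$. If $a_1$ and $b_1$ are multiplicatively independent and $P_1$ has an irrational coefficient then
\[P_1(m,n)a_1^mb_1^n+\dots+P_s(m,n)a_s^mb_s^n\]
is dense, and it remains so after any split function is added to it.
\end{corollary}

We next consider multiples $\alpha U$ of an integer valued exponential polynomial $U$, without assuming that there is an independent root. Call a function $w$ \emph{virtually split} if there is an $N\in\N$ such that $\vn\mapsto w(N\vn+\vr)$ is split for every $\vr\in\{0,\dots,N-1\}^2$. Let $K_U$ be the number field generated by the coordinates of the roots of $U$.

\begin{theorem}\label{thm:2}
Let $U$ be an integer valued exponential polynomial which is not virtually split. Then $\alpha U+w$ is dense for every real $\alpha\notin K_U$ and every virtually split $w$.
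\end{theorem}

The choice $w=-\alpha U$ shows that the hypothesis on $U$ is necessary. We will see in Section \ref{sec:conclusion} that irrational elements of $K_U$ can really be exceptions. For products, however, this never happens, and we obtain a complete answer. An \emph{integer linear recurrence} is an integer sequence $u_m=\sum_\theta P_\theta(m)\theta^m$, $m\ge0$, whose roots $\theta$ are distinct non-zero algebraic integers with $P_\theta\ne0$. The root $\theta$ is \emph{repeated} if $P_\theta$ is not constant.

\begin{theorem}\label{thm:3}
Let $(u_m)$ and $(v_n)$ be unbounded integer linear recurrences. If one of them has a repeated root, or if their roots together generate a multiplicative group of rank at least two, then $u_mv_n\alpha$ is dense for every irrational $\alpha$. Otherwise there are uncountably many $\alpha$ for which the closure of $\{u_mv_n\alpha\}$ in $\R/\Z$ is countable.
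\end{theorem}

When $u_m=a^m$ and $v_n=b^n$ this is Furstenberg's theorem together with its converse. It also shows that $(2^m-1)(3^n-1)\alpha$ is dense for every irrational $\alpha$. The two sequences need not be different. If $(t_m)$ is the Tribonacci sequence then $t_mt_n\alpha$ is dense for every irrational $\alpha$. For the Fibonacci sequence $(f_m)$ the corresponding statement fails for $f_mf_n\alpha$ and holds for $mf_mf_n\alpha$.

\section{Preliminaries for the proof of Theorem \ref{thm:1}}\label{sec:prelim1}

\subsection{Exponential polynomials and toral endomorphisms}\label{sec:torus}

The functions $m^in^j\lambda^{\vn}$ are linearly independent on $\N_0^2$, so the representation (\ref{eqn:exppoly}) is unique, and we use it to define $F$ on all of $\Z^2$. By uniqueness $F$ is real valued exactly when $P_{\bar\lambda}=\overline{P_\lambda}$ for all $\lambda$. Applying automorphisms $\sigma$ of $\C$ we see in the same way that $F$ is rational valued (on $\N_0^2$ or, equivalently, on $\Z^2$) exactly when
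\begin{equation}\label{eqn:galois}
P_\lambda\in\Q(\lambda_1,\lambda_2)[m,n]\quad\text{and}\quad P_{\sigma\lambda}=\sigma P_\lambda\quad\text{for all }\lambda,\sigma .
\end{equation}
The same remarks apply in one variable. The words `integer valued' always refer to the values on $\N_0^2$.

Let $\mathcal R$ be a finite Galois stable set of independent pairs and let $d:\mathcal R\to\N_0$ be Galois invariant. Let $V$ be the space of real valued exponential polynomials with roots in $\mathcal R$ and with $\deg P_\rho\le d(\rho)$ for all $\rho\in\mathcal R$, and let $L\subseteq V$ be the subgroup of integer valued elements. Since an element of $V$ is determined by its values on a fixed finite subset of $\N_0^2$, the group $L$ is discrete. It also spans $V$, because it contains the functions
\begin{equation}\label{eqn:traces}
m^in^j\Tr_{\Q(\rho_1,\rho_2)/\Q}(\beta\rho^{\vn}),\qquad i+j\le d(\rho),
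\end{equation}
for all algebraic integers $\beta\in\Q(\rho_1,\rho_2)$. Thus $X=V/L$ is a torus.

The shifts $(T^{\va}G)(\vn)=G(\vn+\va)$ give an action of $\Z^2$ on $V$, and for $\va\in\N_0^2$ they induce surjective endomorphisms of $X$. The eigenvalues of $T^{\va}$ are the numbers $\rho^{\va}$, so
\begin{equation}\label{eqn:invertible}
T^{\va}-1\ \text{ is invertible on $V$ for all non-zero }\va\in\Z^2 .
\end{equation}

\subsection{Entropy and measure rigidity}

We refer to \cite[Chapters 7 and 8]{Wal} for the basic properties of the topological entropy $\htop$ and the metric entropy $h_\mu$. A \emph{solenoid} is a compact abelian group whose dual is torsion free of finite rank. We need the following part of a theorem of Einsiedler and Lindenstrauss.

\begin{theorem}{\cite[Theorem 1.1]{EL}}\label{thm:EL}
Let $\Z^2$ act by automorphisms on a solenoid $\tilde X$, with no virtually cyclic factor, and let $\tilde\mu$ be an ergodic invariant probability measure. Then there is a subgroup $\Lambda\subseteq\Z^2$ of finite index such that $\tilde\mu$ is the average of finitely many ergodic $\Lambda$-invariant probability measures $\mu_j$ with the following property. Each $\mu_j$ is invariant under translation by a closed $\Lambda$-invariant subgroup $G_j$, and its image in $\tilde X/G_j$ has zero entropy for every element of $\Lambda$.
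\end{theorem}

Here a factor is a non-trivial quotient by a closed invariant subgroup. On a virtually cyclic factor some non-zero element of $\Z^2$ acts as the identity, and this is all that we need to know about the notion. The next lemma puts the theorem in the form in which we will use it. The averaging argument in its first paragraph is also used in \cite{EKL}.

\begin{lemma}\label{lem:rigid}
Let $X$ be as in Section \ref{sec:torus}, let $x\in X$, and let $Y$ be the closure of $\{T^{\vn}x:\vn\in\N_0^2\}$. Suppose that $\htop(T^{\vg}|_Y)>0$ for some $\vg\in\N^2$. Then there are a subgroup $\Lambda\subseteq\Z^2$ of finite index, a non-zero $\Lambda$-invariant subspace $E\subseteq V$, and sets
\[\Phi_k=\va_k+(\Lambda\cap[0,R_k]^2),\qquad \va_k\in\N_0^2,\quad R_k\to\infty,\]
such that the points $T^{\vn}x$, $\vn\in\Phi_k$, become equidistributed as $k\to\infty$ with respect to a measure which is invariant under translation by $E$.
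\end{lemma}

\begin{proof}
The variational principle gives a $T^{\vg}$-invariant measure $\nu_0$ on $Y$ with positive entropy. For $\vn\in\N_0^2$ the measures $\nu_0$ and $T^{\vn}_*\nu_0$ have the same entropy. Indeed each is a factor of the other, since $k\vg-\vn\in\N_0^2$ for large $k$. Entropy is affine, and it is upper semicontinuous because $T^{\vg}$ is smooth \cite{New}. Hence any limit point of the averages of $T^{\vn}_*\nu_0$ over $\vn\in[0,R]^2$ is invariant under all of $\N_0^2$ and has positive entropy for $T^{\vg}$. The invariant measures on $Y$ which maximize this entropy form a compact face. Taking an extreme point of it, we obtain an ergodic invariant measure $\mu$ on $Y$ with $h_\mu(T^{\vg})>0$.

Now pass to the solenoid
\[\tilde X=\{(x_{\vn})_{\vn\in\Z^2}:x_{\vn}\in X,\ x_{\vn+\va}=T^{\va}x_{\vn}\text{ for all }\vn\in\Z^2,\ \va\in\N_0^2\},\]
on which $\Z^2$ acts by shifts. Its dual group embeds equivariantly in the dual space of $V$, so by (\ref{eqn:invertible}) no non-trivial character is fixed by a non-zero element of $\Z^2$. Hence there is no virtually cyclic factor. The measure $\mu$ lifts to an ergodic invariant measure on $\tilde X$, to which we apply Theorem \ref{thm:EL}. Fix a positive multiple $\vg'\in\Lambda$ of $\vg$. Some $\mu_j$ has positive entropy for $\vg'$. As finite-to-one factor maps preserve entropy, the group $G_j$ is infinite.

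Let $G'$ be the image of $G_j$ under the projection $(x_{\vn})\mapsto x_{\mathbf 0}$. By $\Lambda$-invariance the coordinates $x_{-k\vg'}$, $k\ge0$, embed $G_j$ in an inverse limit of copies of $G'$. If $G'$ were finite then $G_j$ would be finite too. Therefore the Lie algebra $E\subseteq V$ of $G'$ is non-zero. It is invariant under $\Lambda\cap\N_0^2$ and hence under $\Lambda$. The projection $\nu$ of $\mu_j$ to $X$ is supported on $Y$ and is invariant under translation by $E$.

By the ergodic theorem there are $y\in Y$ and $R_k\to\infty$ such that the points $T^{\vn}y$, $\vn\in\Lambda\cap[0,R_k]^2$, become equidistributed with respect to $\nu$. To finish, choose $\va_k$ with $T^{\va_k}x$ so close to $y$ that $T^{\vn+\va_k}x$ is within $1/k$ of $T^{\vn}y$ for all of these $\vn$.
\end{proof}

\subsection{Uniform distribution}

Write $e(x)=e^{2\pi ix}$. A sequence of finite sets $\Phi_k\subseteq\N_0^2$ is a \emph{F\o lner sequence} for a subgroup $\Lambda\subseteq\Z^2$ if $|(\Phi_k+\va)\triangle\Phi_k|=o(|\Phi_k|)$ for each $\va\in\Lambda$. Given $\ve_1,\dots,\ve_s\in\Z^2$ and $\vh=(h_1,\dots,h_s)\in\Z^s$ we set
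\[\Delta_{\vh}=(T^{h_1\ve_1}-1)\cdots(T^{h_s\ve_s}-1),\]
where the shifts now act on arbitrary functions on $\Z^2$. We will use van der Corput's difference theorem in the following form.

\begin{lemma}\label{lem:vdC}
Let $f:\Z^2\to\R$, let $(\Phi_k)$ be a F\o lner sequence for $\Lambda$, and let $\ve_1,\dots,\ve_s\in\Lambda$. If
\begin{equation}\label{eqn:vdC}
\lim_{k\to\infty}\frac1{|\Phi_k|}\sum_{\vn\in\Phi_k}e\big(h_0\Delta_{\vh}f(\vn)\big)=0
\end{equation}
for all non-zero integers $h_0,h_1,\dots,h_s$, then $f$ is dense.
\end{lemma}

\begin{proof}
Suppose that $A:\Z^2\to\C$ has modulus one, that $\ve\in\Lambda$, and that the averages of $A(\vn+h\ve)\overline{A(\vn)}$ over $\Phi_k$ tend to zero for every $h\ne0$. For any $H\in\N$ the F\o lner property and the Cauchy--Schwarz inequality give
\[\limsup_{k\to\infty}\Big|\frac1{|\Phi_k|}\sum_{\vn\in\Phi_k}A(\vn)\Big|^2\le\limsup_{k\to\infty}\frac1{|\Phi_k|}\sum_{\vn\in\Phi_k}\Big|\frac1H\sum_{h=1}^HA(\vn+h\ve)\Big|^2=\frac1H .\]
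So the averages of $A$ tend to zero. Using this $s$ times we find that the averages of $e(h_0f)$ tend to zero for all $h_0\neq0$, and Weyl's criterion applies.
\end{proof}

\subsection{Linear forms in logarithms}

The last ingredient is a standard consequence of the estimates of Baker and W\"ustholz.

\begin{theorem}{\cite{BW}}\label{thm:BW}
For every independent pair $\lambda$ there is a $\kappa>0$ such that
\[|\lambda_1^m\lambda_2^n-1|\ge\big(2\max(|m|,|n|)\big)^{-\kappa}\quad\text{for all non-zero }(m,n)\in\Z^2 .\]
\end{theorem}

\section{Proof of Theorem \ref{thm:1}}\label{sec:proof1}

Let $F_1$ be the sum of the terms of $F$ whose roots are independent. It is real valued. Choose $\mathcal R$ and $d$ in Section \ref{sec:torus} so that $F_1\in V$, $\lambda\in\mathcal R$, and $d(\lambda)=i+j$. Let $x$ be the image of $F_1$ in $X$ and let $Y$ be its orbit closure. Most of the work goes into showing that $Y$ has positive entropy.

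We start by passing to a factor without Jordan blocks. Let
\[K_\R=\{(z_\sigma)_{\sigma:K\to\C}:z_\sigma\in\C,\ z_{\bar\sigma}=\overline{z_\sigma}\},\]
with the norm $|z|=\max_\sigma|z_\sigma|$, and regard $K$ as a subring of $K_\R$ in the usual way. Define $\phi:V\to K_\R$ by letting $\phi(G)_\sigma$ be the coefficient of $m^in^j(\sigma\lambda)^{\vn}$ in $G$. Translation does not affect the coefficient of $m^in^j$ in a polynomial of degree at most $i+j$, and so
\[\phi(T^{\va}G)=\lambda^{\va}\phi(G).\]
By (\ref{eqn:galois}) and (\ref{eqn:traces}) the finitely generated group $M=\phi(L)$ lies in $K$ and contains its ring of integers, so it is a lattice in $K_\R$. Let $Y_0$ be the image of $Y$ in the torus $K_\R/M$, and let $Z\subseteq K_\R$ be the preimage of $Y_0-Y_0$. The set $Z$ is closed, and $\lambda^{\va}Z\subseteq Z$ for all $\va\in\N_0^2$.

Put $c=\phi(F_1)=(c_\sigma)$. By compactness there are $\va_l\neq\vb_l$ in $\N_0^2$ and vectors $z_l\to0$ with
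\[z_l\in(\lambda^{\va_l}-\lambda^{\vb_l})c+M\subseteq Z .\]
Each $z_l$ has a non-zero coordinate at some $\sigma$ for which $\sigma\lambda$ is expanding. Otherwise, dividing by the non-zero element $\lambda^{\va_l}-\lambda^{\vb_l}$ of $K$, we would find a $\beta$ satisfying (\ref{eqn:hyp1}). After passing to a subsequence we may assume that the same embedding $\sigma_0$ serves for all $l$.

For each $\sigma$ define a linear form on $\R^2$ by
\[\ell_\sigma(m,n)=m\log|\sigma\lambda_1|+n\log|\sigma\lambda_2| .\]
Since $\sigma_0\lambda$ is expanding there is a $\vg\in\N^2$ with $\ell_{\sigma_0}(\vg)>0$. Let $k_l$ be the least $k\ge0$ with $|\lambda^{k\vg}z_l|\ge1$. Then $k_l\to\infty$, and along a subsequence the bounded vectors $\lambda^{k_l\vg}z_l$ converge to some $y\neq0$. For each $\vn\in\Z^2$ the point $k_l\vg+\vn$ eventually lies in $\N_0^2$, and therefore
\begin{equation}\label{eqn:fullorbit}
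\lambda^{\vn}y\in Z\quad\text{for all }\vn\in\Z^2 .
\end{equation}
Let $I=\{\sigma:y_\sigma\neq0\}$. As $z_l\to0$, we have $\ell_\sigma(\vg)>0$ for every $\sigma\in I$.

Next we find a direction in which the orbit (\ref{eqn:fullorbit}) stays bounded while one of its coordinates stays away from zero. Let $\tau\in I$ maximize the ratio $\ell_\sigma(1,0)/\ell_\sigma(\vg)$, call the maximum $r$, and let $\ve\in\R^2$ be the positive multiple of $(1,0)-r\vg$ with supremum norm $2$. Then
\[\ell_\tau(\ve)=0\qquad\text{and}\qquad\ell_\sigma(\ve)\le0\quad\text{for all }\sigma\in I .\]
For $k\in\N$ let $\vn_k\in\Z^2$ be a point nearest to $k\ve$, and put $y^{(k)}=\lambda^{\vn_k}y\in Z$. The points $\vn_k$ are distinct, the vectors $y^{(k)}$ are bounded, and the numbers $|y^{(k)}_\tau|$ are bounded away from zero. Theorem \ref{thm:BW}, applied to $\tau\lambda$, now gives a $\kappa'>0$ such that for all large $N$,
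\begin{equation}\label{eqn:sep}
\big|y^{(k)}_\tau-y^{(k')}_\tau\big|=\big|y^{(k')}_\tau\big|\cdot\big|(\tau\lambda)^{\vn_k-\vn_{k'}}-1\big|\ge N^{-\kappa'},\qquad 1\le k<k'\le N .
\end{equation}

Choose $\epsilon>0$ so that every non-zero element of $M$ has norm greater than $2|\lambda^{\vg}|\epsilon$. There is a $\gamma>0$, independent of $N$, such that at least $\gamma N$ of the vectors $y^{(1)},\dots,y^{(N)}$ lie in a set of diameter at most $\epsilon$. Let $z$ be the difference of two of them. By (\ref{eqn:sep}) and the inequality $\ell_\tau(\vg)>0$, the least $t\ge0$ with $|\lambda^{t\vg}z|>\epsilon$ satisfies $t<C\log N$, where $C$ does not depend on $N$. For this $t$ we also have $|\lambda^{t\vg}z|\le|\lambda^{\vg}|\epsilon$, so the distance from $\lambda^{t\vg}z$ to $M$ exceeds $\epsilon$. Hence $Y_0-Y_0$ contains at least $\gamma N$ points which are $(\lceil C\log N\rceil,\epsilon)$-separated under multiplication by $\lambda^{\vg}$, and its topological entropy is at least $1/C$. Since $Y_0-Y_0$ is a factor of $Y\times Y$, it follows that
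\[\htop(T^{\vg}|_Y)\ge\frac1{2C}>0 .\]
Let $\Lambda$, $E$, and $(\Phi_k)$ be given by Lemma \ref{lem:rigid}. Fix $\vr\in\N_0^2$ at which some element of $E$ does not vanish.

It remains to remove $F-F_1+w$. Each term $P_\rho(\vn)\rho^{\vn}$ of $F-F_1$ satisfies $\rho^{\va}=1$ for some non-zero $\va\in\Lambda$, and it is annihilated by any product of $\deg P_\rho+1$ operators of the form $T^{h\va}-1$. Each summand of $w$ is invariant under some non-zero element of $\Lambda$. So there are non-zero $\ve_1,\dots,\ve_s\in\Lambda$, not necessarily distinct, for which
\begin{equation}\label{eqn:kill}
\Delta_{\vh}(F+w)=\Delta_{\vh}F_1\quad\text{for all }\vh\in\Z^s .
\end{equation}
Fix non-zero integers $h_0,\dots,h_s$. Take $\vb\in\Lambda$ with coordinates so large that the linear functional
\[\psi(G)=h_0\,(T^{\vb}\Delta_{\vh}G)(\vr),\qquad G\in V,\]
involves only values of $G$ on $\N_0^2$. Then $\psi(L)\subseteq\Z$, so $e(\psi)$ is a character of $X$. By (\ref{eqn:invertible}) the operator $T^{\vb}\Delta_{\vh}$ maps $E$ onto itself, so $\psi$ is not identically zero on $E$. Thus $e(\psi)$ has integral zero against any measure which is invariant under translation by $E$. In view of (\ref{eqn:kill}) this gives
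\[\frac1{|\Phi_k|}\sum_{\vn\in\Phi_k}e\big(h_0\Delta_{\vh}(F+w)(\vn+\vr+\vb)\big)=\frac1{|\Phi_k|}\sum_{\vn\in\Phi_k}e\big(\psi(T^{\vn}F_1)\big)\longrightarrow0 .\]
By the F\o lner property the shift by $\vb$ may be dropped. Lemma \ref{lem:vdC}, applied to the sets $\Phi_k+\vr$, completes the proof of the theorem.

\begin{proof}[Proof of Corollary \ref{cor:1}]
Call the given sum $F$. Let $d$ be the largest degree of a monomial with an irrational coefficient in $P_1$, let $R$ be the part of $P_1$ of degree greater than $d$, and put $G=R(m,n)a_1^mb_1^n$. Since $R$ has rational coefficients, $G$ is eventually periodic modulo one in both variables. Hence there is an $N\in\N$ for which $G(Nm+N,Nn+N)$ is constant modulo one on $\N_0^2$. The pairs $(a_k^N,b_k^N)$ are distinct. In $(F-G)(Nm+N,Nn+N)$ the coefficient of the root $(a_1^N,b_1^N)$ therefore has degree $d$, and one of its monomials of degree $d$ has an irrational coefficient. Split functions remain split after this substitution, so Theorem \ref{thm:1} applies with $K=\Q$.
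\end{proof}

\section{Preliminaries for the proof of Theorem \ref{thm:2}}\label{sec:prelim2}

We will use Kronecker's theorem that a non-zero algebraic integer which is not a root of unity has a conjugate of modulus greater than one. First we record what Theorem \ref{thm:1} says about multiples of an integer valued exponential polynomial.

\begin{lemma}\label{lem:indep}
Let $U$ be an integer valued exponential polynomial with an independent root $\lambda$, let $\alpha\in\R$, and let $w$ be split. If $\alpha U+w$ is not dense then there is a $\beta\in\Q(\lambda_1,\lambda_2)$ such that $\sigma\beta=\alpha$ whenever $\sigma\lambda$ is expanding. In particular $\alpha\in K_U$.
\end{lemma}

\begin{proof}
Let $c\neq0$ be the coefficient of a monomial of top degree in $P_\lambda$. By (\ref{eqn:galois}) all of the polynomials $P_{\sigma\lambda}$ have the same degree, and in the notation of Theorem \ref{thm:1} for $F=\alpha U$ we have $c_\sigma=\alpha\,\sigma c$. That theorem provides an element satisfying (\ref{eqn:hyp1}), and we divide it by $c$. Some $\sigma\lambda$ is expanding by Kronecker's theorem, which gives the last claim.
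\end{proof}

When there are no independent roots, density has to come from the polynomial coefficients. Let $\|x\|$ be the distance from $x\in\R$ to $\Z$. We need Weyl's inequality in the following well known form.

\begin{theorem}[{see \cite[Section 4]{GT}}]\label{thm:Weyl}
For $d\in\N$ and $\eta>0$ there is a constant $C(d,\eta)$ with the following property. If $p(t)=\gamma t^d+\cdots$ is a real polynomial of degree at most $d$, and if the average of $e(p(t))$ over $H$ consecutive integers has modulus at least $\eta$, then $\|q\gamma\|\le C(d,\eta)/H$ for some integer $1\le q\le C(d,\eta)$.
\end{theorem}

In our application $\gamma$ will run through the terms of a recurrence in one variable. Call a non-zero sequence $c:\Z\to\Q$ \emph{non-degenerate} if
\[c(k)=\sum_\theta Q_\theta(k)\theta^k,\]
where the $Q_\theta$ are non-zero polynomials, the $\theta$ are distinct non-zero algebraic integers, and neither the $\theta$ nor the ratios of two distinct $\theta$ are roots of unity. Let $S$ denote the shift on sequences. The minimal polynomial of $S$ on $c$ is
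\begin{equation}\label{eqn:minpoly}
f(x)=\prod_\theta(x-\theta)^{\deg Q_\theta+1},
\end{equation}
and it has integer coefficients by (\ref{eqn:galois}). The next lemma shows that one term of $\alpha c$ which is far from being rational forces most nearby terms of all its differences away from the integers.

\begin{lemma}\label{lem:spread}
Let $c$ be non-degenerate, let $\eta>0$, and let $\mathcal C$ be a finite set of sequences of the form $q(S^{b_1}-1)\cdots(S^{b_s}-1)c$, with $q,b_1,\dots,b_s$ non-zero integers. Then there are $B,Q,W\in\N$, with $W\ge1/\eta$, such that for all $\alpha\in\R$, $k_0\in\Z$, and $c'\in\mathcal C$, the inequality
\begin{equation}\label{eqn:spread}
\|\alpha c'(k)\|\ge B^{-1}\|Q\alpha c(k_0)\|
\end{equation}
holds for all but at most $\eta W$ of the integers $k_0\le k<k_0+W$.
\end{lemma}

\begin{proof}
Let $R=\deg f$. By Szemer\'edi's theorem \cite{Sze} there is a $W\ge1/\eta$ such that every subset of $\{0,\dots,W-1\}$ with more than $\eta W$ elements contains a progression $a,a+t,\dots,a+(R-1)t$ with $1\le t\le W$.

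The rational span of the shifts of $c$ is isomorphic to $\Q[x]/(f)$, with $c$ corresponding to $1$ and $S$ to multiplication by $x$. No $\theta$ is zero or a root of unity, so $S^ac'$ corresponds to a unit for every $c'\in\mathcal C$. Moreover $1,x^t,\dots,x^{(R-1)t}$ is a basis. Indeed if $f$ divides $g(x^t)$ then $g$ vanishes to order at least $\deg Q_\theta+1$ at each of the distinct points $\theta^t$, so that $g=0$ or $\deg g\ge R$. For each progression and each $c'\in\mathcal C$ we therefore have an identity
\[Qc=\sum_{l=0}^{R-1}r_lS^{a+lt}c',\qquad r_l\in\Z,\quad\sum_l|r_l|\le B .\]
There are only finitely many cases, so $Q$ and $B$ can be chosen to be the same for all of them. Evaluating at $k_0$ and multiplying by $\alpha$, we see that (\ref{eqn:spread}) holds for at least one of the integers $k=k_0+a+lt$. The set where (\ref{eqn:spread}) fails thus contains no progression of length $R$.
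\end{proof}

The final lemma is a version of a classical argument of Pisot.

\begin{lemma}\label{lem:pisot}
If $c$ is non-degenerate, $\xi\in\R$, and $\|\xi c(k)\|\to0$ as $k\to+\infty$, then $\xi\in\Q(\theta)$ for some root $\theta$ of $c$.
\end{lemma}

\begin{proof}
Write $\xi c(k)=N(k)+\epsilon(k)$ with $N(k)\in\Z$ and $\epsilon(k)\to0$. With $f$ as in (\ref{eqn:minpoly}), the integer sequence $f(S)N=-f(S)\epsilon$ tends to zero and so it vanishes eventually. Hence for large $k$ we have $N(k)=\sum_\theta R_\theta(k)\theta^k$, where $R_\theta$ has coefficients in $\Q(\theta)$. Choose a root with $|\theta|>1$. For large $k$ the sequence $(\xi Q_\theta(k)-R_\theta(k))\theta^k$ is obtained from $\epsilon$ by applying a polynomial in $S$, so it tends to zero. This forces $\xi Q_\theta=R_\theta$.
\end{proof}

\section{Proof of Theorem \ref{thm:2}}\label{sec:proof2}

Suppose for the moment that $U$ has no independent root and that the coordinates of its roots generate a torsion free group. Then for each root $\lambda\neq(1,1)$ the kernel of $\vn\mapsto\lambda^{\vn}$ is generated by a primitive vector $\ve$, which is unique up to sign. We call $\ve$ the \emph{direction} of $\lambda$. The heart of the proof is the following lemma, whose first case will also be needed for Theorem \ref{thm:3}.

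\begin{lemma}\label{lem:jordan}
Let $U$ be an integer valued exponential polynomial as above. Suppose that some root $\lambda\neq(1,1)$, with direction $\ve$, satisfies $T^{\ve}P_\lambda\neq P_\lambda$. Let $\alpha\in\R\setminus\Q$ and assume that either
\begin{enumerate}
\item[(i)] one of $\pm\ve$ lies in $\N_0^2$, or
\item[(ii)] $\alpha\notin K_U$.
\end{enumerate}
Then $\alpha U+w$ is dense for every split $w$.
\end{lemma}

\begin{proof}
We complete $\ve$ to a basis $\ve,\vf$ of $\Z^2$ and write $\vn=t\ve+k\vf$. If (i) holds we can take both $\ve$ and $\vf$ in $\N_0^2$. If (i) fails then $\pm\ve=(b,-a)$ with $a,b\in\N$ coprime, and we choose $\vf$ so that $k=am+bn$. In either case $\theta=\rho^{\vf}$ is an algebraic integer for every root $\rho$ with direction $\ve$; in the second case this is because $\rho=(\theta^a,\theta^b)$.

Let $U^*$ be the sum of the terms of $U$ whose roots have direction $\ve$. These roots form a Galois stable set, so $U^*$ is rational valued. By hypothesis
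\[U^*(t\ve+k\vf)=c(k)t^d+(\text{terms of lower degree in }t),\]
with $d\ge1$ and $c\neq0$. The roots of $c$ are among the numbers $\rho^{\vf}$, which are distinct, are different from $1$, and lie in a torsion free group. So $c$ is non-degenerate.

As in the derivation of (\ref{eqn:kill}), there are vectors $\ve_1,\dots,\ve_s$, none of them a multiple of $\ve$, such that every $\Delta_{\vh}$ annihilates $U-U^*$ and those summands of $w$ which are not invariant under $\ve$. (For the root $(1,1)$ we use the vector $\vf$ repeatedly.) Let $b_l\neq0$ be the $\vf$-coordinate of $\ve_l$. For fixed $k$ the function
\[t\mapsto\Delta_{\vh}(\alpha U+w)(t\ve+k\vf)\]
is then a polynomial of degree at most $d$, in which the coefficient of $t^d$ is $\alpha c_{\vh}(k)$, where
\[c_{\vh}=(S^{h_1b_1}-1)\cdots(S^{h_sb_s}-1)c .\]

Fix $j\in\N$, and put $\eta=1/j$ and $C=C(d,\eta)$, assuming as we may that $C\ge1$. Apply Lemma \ref{lem:spread}, with $\eta/C$ in place of $\eta$, to
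\[\mathcal C=\{qh_0c_{\vh}:1\le q\le C,\ 0<|h_0|,\dots,|h_s|\le j\},\]
and let $B,Q,W$ be the resulting integers. We claim that there is a $\delta>0$ such that for every $H\in\N$ we can find $t_0,k_0\in\Z$ with
\begin{equation}\label{eqn:claim}
\|Q\alpha c(k_0)\|\ge\delta
\end{equation}
for which the parallelogram
\[\Phi=\{t\ve+k\vf:t_0\le t<t_0+H,\ k_0\le k<k_0+W\}\]
lies in $\N_0^2$. If (i) holds, take $t_0=0$ and any fixed $k_0\ge0$ with $c(k_0)\ne0$, and use the irrationality of $\alpha$. If (i) fails, a suitable $t_0$ exists for every sufficiently large $k_0$. In this case (ii) and Lemma \ref{lem:pisot} show that, for some $\delta>0$, inequality (\ref{eqn:claim}) holds for arbitrarily large $k_0$. This proves the claim.

Now take $H>\max(j,BC/\delta)$ and call the resulting parallelogram $\Phi_j$. Suppose that $0<|h_0|,\dots,|h_s|\le j$. For all but at most $\eta W$ values of $k\in[k_0,k_0+W)$ we have
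\[\|qh_0\alpha c_{\vh}(k)\|\ge\delta/B>C/H\quad\text{for every }1\le q\le C .\]
For these $k$ Theorem \ref{thm:Weyl} bounds the modulus of the average over $t$ by $\eta$, and so
\[\Big|\frac1{|\Phi_j|}\sum_{\vn\in\Phi_j}e\big(h_0\Delta_{\vh}(\alpha U+w)(\vn)\big)\Big|\le\frac2j .\]
Both $H$ and $W$ are at least $j$, so $(\Phi_j)$ is a F\o lner sequence for $\Z^2$. The result follows from Lemma \ref{lem:vdC}.
\end{proof}

Now let $U$, $\alpha$, and $w$ be as in Theorem \ref{thm:2}. In the definition of a virtually split function the integer $N$ can be replaced by any of its multiples. Choose $N$ so that it works for $w$ and so that the $N$th powers of the coordinates of the roots of $U$ generate a torsion free group. There is an $\vr$ for which $U'(\vn)=U(N\vn+\vr)$ is not split, while $w'(\vn)=w(N\vn+\vr)$ is split. We have $K_{U'}\subseteq K_U$, and it is enough to show that $\alpha U'+w'$ is dense.

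If $U'$ has an independent root this follows from Lemma \ref{lem:indep}. If it does not, we check that Lemma \ref{lem:jordan} applies. Suppose that the coefficient of every root $\lambda\ne(1,1)$ of $U'$ were invariant under the direction of $\lambda$. Then the terms with a given direction would add up to a real function of a single integral linear form. The term with root $(1,1)$ is a real polynomial, and hence a linear combination of powers of such forms. So $U'$ would be split, which is a contradiction. Case (ii) of Lemma \ref{lem:jordan} now finishes the proof.

\section{Proof of Theorem \ref{thm:3}}\label{sec:proof3}

Put $U(m,n)=u_mv_n$. Its roots are all of the pairs $(\theta,\vartheta)$ with $\theta$ a root of $u$ and $\vartheta$ a root of $v$.

Suppose first that one such pair $(\theta,\vartheta)$ is independent and that $\alpha U$ is not dense. We must show that $\alpha\in\Q$. By Lemma \ref{lem:indep} we have $\alpha\in K_U$. Let $\mathcal G$ be the Galois group of $K_U/\Q$ and let $\mathcal H$ be the stabilizer of $\alpha$. The same lemma shows that
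\begin{equation}\label{eqn:stab}
\sigma\in\mathcal H\quad\text{if $\lambda$ and $\sigma\lambda$ are both expanding for some independent root $\lambda$.}
\end{equation}
After conjugating the pair we may assume that $|\theta|>1$. Let $\vartheta_0$ be a conjugate of $\vartheta$ with $|\vartheta_0|>1$.

Assume that $\mathcal H\neq\mathcal G$ and let $\sigma\notin\mathcal H$. Applying (\ref{eqn:stab}) to $(\theta,\vartheta)$ gives $|\sigma\theta|\le1$. The root $(\theta,\sigma^{-1}\vartheta_0)$ and its image $(\sigma\theta,\vartheta_0)$ are both expanding, so by (\ref{eqn:stab}) they are not independent. Neither coordinate is a root of unity, and on comparing moduli we find that
\begin{equation}\label{eqn:relation}
(\sigma\theta)^a\vartheta_0^b=1\quad\text{for some }a,b\in\N .
\end{equation}
In particular $\theta$ is a unit. Write $[x]$ for the class of $x$ in the rational vector space $K_U^\times\otimes\Q$. By (\ref{eqn:relation}), $[\sigma\theta]$ is a negative multiple of $[\vartheta_0]$ for every $\sigma\notin\mathcal H$. If $\tau\in\mathcal H$ then $\sigma\tau\notin\mathcal H$, so $[\sigma\tau\theta]$ is a positive multiple of $[\sigma\theta]$, and hence $[\tau\theta]$ is a positive multiple of $[\theta]$. Since $\theta$ is a unit we have $\sum_{\tau\in\mathcal G}[\tau\theta]=0$, and it follows that $[\vartheta_0]\in\Q[\theta]$. The line $\Q[\theta]$ therefore contains the classes of all conjugates of $\theta$, so it is stable under $\mathcal G$. But then it contains $[\vartheta]$, contrary to independence. Thus $\mathcal H=\mathcal G$ and $\alpha\in\Q$.

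Suppose next that all roots of one of the sequences, say $u$, are roots of unity. Being unbounded, $u$ has a repeated root, and it agrees on some arithmetic progression with a non-constant rational polynomial. Fixing $n$ with $v_n\neq0$, we obtain density for every irrational $\alpha$ from Weyl's equidistribution theorem.

In the remaining case each sequence has a root of infinite order and no pair $(\theta,\vartheta)$ is independent. Then the group generated by all of the roots has rank one. For a suitable $N$ its subgroup of $N$th powers is infinite cyclic, say with generator $\omega$. This subgroup is Galois stable, so every conjugate of $\omega$ equals $\omega^{\pm1}$. Also some non-zero power of $\omega$ is an algebraic integer. After doubling $N$ and inverting $\omega$ if necessary, we conclude that $\omega\ge2$ is either a rational integer or a real quadratic unit with conjugate $\omega^{-1}$. The roots of the sequences $u_{Nm+r}$ and $v_{Nn+s}$, $0\le r,s<N$, are powers of $\omega$.

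Assume that one of the sequences, say $u$, has a repeated root. Then so does $u_{Nm+r}$ for some $r$, since otherwise $u$ would be annihilated by a squarefree polynomial of the form $g(S^N)$. Similarly $v_{Nn+s}$ has a root other than $1$ for some $s$. So
\[U'(m,n)=u_{Nm+r}v_{Nn+s}\]
has a term $P(m)R(n)\omega^{am+bn}$ with $P$ non-constant, $R\ne0$, and $b\neq0$. The direction $\ve$ of this root is parallel to $(b,-a)$, and $P(m)R(n)$ is not invariant under it. If $\omega\in\Z$ then $K_{U'}=\Q$, and case (ii) of Lemma \ref{lem:jordan} applies to every irrational $\alpha$. If $\omega$ is quadratic then $\omega^{-b}$ is also a root of $v_{Nn+s}$, so we may arrange that $ab\le0$, and case (i) applies. This proves the first assertion of the theorem.

Finally assume that there are no repeated roots. Then each of the functions $u_{Nm+r}v_{Nn+s}$ is a finite sum of terms $\gamma\omega^{am+bn}$ with $\gamma\in\Q(\omega)$. Consider the uncountably many numbers
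\[\alpha=\sum_{j\ge1}\epsilon_j\omega^{-j!},\qquad\epsilon_j\in\{0,1\}.\]
Finite sums and finite unions of countable compact subsets of $\R/\Z$ are countable and compact. So it suffices to show that $\{\gamma\omega^k\alpha:k\in\Z\}$ has countable closure in $\R/\Z$ for each $\gamma\in\Q(\omega)$. Choose $D\in\N$ for which $D\gamma$ is an algebraic integer, and define
\[\delta_l=\gamma\omega^l\quad(l<0),\qquad \delta_l=\gamma\omega^l-\Tr_{\Q(\omega)/\Q}(\gamma\omega^l)\quad(l\ge0).\]
Then $\delta_l=O(\omega^{-|l|})$, and
\[\gamma\omega^k\alpha\in\sum_{j\ge1}\epsilon_j\delta_{k-j!}+D^{-1}\Z .\]
As $|k|\to\infty$ the terms of this sum, apart from one with $|k-j!|$ minimal, contribute $o(1)$ in total. Every limit point therefore lies in the countable set $(\{0\}\cup\{\delta_l:l\in\Z\})+D^{-1}\Z$, and the proof is complete.

\section{Concluding remarks}\label{sec:conclusion}

The condition $\alpha\notin K_U$ in Theorem \ref{thm:2} cannot be weakened to irrationality. For an example let $\lambda=(1+\sqrt2,2+\sqrt2)$, let $\lambda'$ be the conjugate pair, and put $U(\vn)=\lambda^{\vn}+\lambda'^{\,\vn}$. The pair $\lambda$ is independent, so no product of operators $T^{\va}-1$ with $\va\neq\mathbf 0$ annihilates $U$, and hence $U$ is not virtually split. However
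\[\sqrt2\,U(\vn)=\Tr_{\Q(\sqrt2)/\Q}(\sqrt2\,\lambda^{\vn})+2\sqrt2\,\lambda'^{\,\vn},\]
which tends to zero modulo one because both coordinates of $\lambda'$ lie in $(-1,1)$. The same example shows that Theorem \ref{thm:1} can fail when (\ref{eqn:hyp1}) has a solution.

Theorem \ref{thm:2} says nothing about $\alpha U$ when $U$ is virtually split. We have dealt with this case for products, but not for sums such as $2^m+3^n$. Our arguments are insensitive to the addition of split functions, so such sums need a different method.

Lastly, our proofs use compactness and give no rate of density. An effective form of (\ref{eqn:fur}) is proved in \cite{BLMV}, and it would be of interest to have one for Theorem \ref{thm:3}. We also do not know whether Theorem \ref{thm:3} has a counterpart for recurrences with polynomial coefficients. The first case to consider is that of $2^mn!\,\alpha$, where there is no longer an underlying action on a fixed torus.

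\end{document}
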